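# No Universally Truthful Online Combinatorial Auction Is Constant-Competitive for XOS Bidders

Claude

*Autonomous unpublished manuscript*

## Abstract

Bidders with XOS valuations over $m$ items arrive in random order. Ignoring incentives, a constant fraction of the optimal welfare can be obtained online. We prove that every universally truthful online mechanism has competitive ratio $\Omega((\log\log m)^{1/13})$, even with arbitrary bundle prices and unlimited computation. We also prove that a constant-competitive, universally truthful prophet inequality needs $\Omega((\log\log m)^{1/13})$ samples per bidder. With the upper bounds of Rubinstein and Singla (2026), both quantities are therefore $(\log\log m)^{\Theta(1)}$.

## 1. Introduction

A valuation is *XOS* if it is the maximum of finitely many nonnegative additive functions, called *clauses*. In an online combinatorial auction, each arriving bidder reports her valuation and irrevocably receives a bundle of unsold items. A mechanism is *universally truthful* if truthful reporting is a dominant strategy for every outcome of its coins. Its competitive ratio is the worst-case ratio of expected optimal welfare to expected welfare.

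In the *secretary model*, adversarial valuations arrive in uniformly random order. In the *$s$-sample prophet model*, valuations are drawn independently from unknown distributions, and the mechanism first sees $s$ samples from each.

### Previous results

Without incentives, constant ratios are known in both models. Ratio $e$ is achievable in the secretary model [KRTV13], and one sample suffices in the prophet model [DKLRS24, CD26]. For unit-demand bidders, the secretary ratio $e$ can be achieved truthfully [Rei19].

For truthful mechanisms with XOS bidders, the secretary ratio was improved from $O(\log m)$ [KV12] to $O((\log\log m)^3)$ [AS19] and $O((\log\log m)^2)$ [AKS21]. The best bound is $O(\log\log m)$, by Rubinstein and Singla [RS26]. They also obtain a truthful $(2+\varepsilon)$-competitive mechanism from $O_\varepsilon(\log\log m)$ samples, improving on polynomially many [DKLRS24].

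Ghuge, Singla and Wang [GSW25] call it "a major open question" whether posted prices can be constant-competitive for submodular/XOS bidders in the secretary model. Dütting et al. [DKLRS24] ask how many samples a truthful constant-competitive mechanism needs. To my knowledge, no super-constant lower bound was known for either question.

### New results

**Theorem 1.** Every universally truthful online mechanism for XOS bidders in the secretary model has competitive ratio $\Omega((\log\log m)^{1/13})$.

**Theorem 2.** Every universally truthful online mechanism for XOS bidders in the $s$-sample prophet model has competitive ratio $\Omega\big((\log\log m)^{1/26}/\sqrt{s+1}\big)$, even for i.i.d. bidders. In particular, a constant ratio requires $s=\Omega((\log\log m)^{1/13})$.

Both bounds are information-theoretic. They cover adaptive item prices, entry fees, and VCG-type bundle prices computed from the complete valuations of earlier bidders. Theorem 1 thus answers the posted-price question negatively for XOS, and hence subadditive, bidders. The theorems do not address submodular valuations, truthfulness in expectation, or offline mechanisms. The exponents are not optimized.

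### The idea and its sources

Segal-Halevi, Hassidim and Aumann [SHA18] obtain truthfulness by computing prices on one random part of a market and posting them to the other. Their Appendix A shows how this can fail with several goods: traders active in two markets carry the sampling error of a large market into a small but valuable one.

Every truthful online mechanism must likewise compute its offer from other bidders. We make that cross-market spillover defeat all such rules. As in their analysis, we handle choices that depend on the sample by a union bound over all possible choices.

We also use secret sharing [Sha79], the combination of fingerprinting and encryption from adaptive data analysis [HU14, SU15], and nested value ranges in the spirit of [BNSV15].

Each item has a value encoded by a secret digit string. A bidder who knows one more digit than the mechanism can place a nearly worthless bid on the item. The mechanism cannot refuse such bids without also refusing the rightful buyers of cheaper, more numerous items. The digits are secret-shared among the bidders, and information passes through three classes of items:

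1. To block bids in a class $d$, the mechanism must use the shares of earlier bidders. Its menu then leaks keys held by those bidders.
2. These keys let the current bidder bid on certain rare items of a class $e$. Items can be sold only once, so later menus must depend on which items these are.
3. From this dependence, later bidders recover the earlier bidders' shares for a third class $c$. Adding their own shares, they outbid the mechanism there.

All this decoding is performed by the maximum over clauses in an XOS valuation.

## 2. Reduction to menus

Fix an arrival order. A *menu mechanism* offers each bidder a nonempty finite menu of pairs $(A,\xi)$, where $A$ is a bundle of unsold items and $\xi$ is a price. The menu is a function of the earlier valuations. The bidder receives an entry maximizing $v(A)-\xi$. Tie-breaking may depend on her valuation.

A universally truthful online mechanism with fixed coins and order allocates as a menu mechanism. To see this, fix the earlier reports and set the later reports to zero, which does not affect the current allocation. The outcomes available to the current bidder form a menu, and truthfulness says that she receives her favorite entry.

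**Proposition 3.** For each sufficiently large integer $k$, with $n=k^{13}$, there are a set $M$ of $2^{2^{O(n)}}$ items, a number $V>0$, and a distribution over XOS profiles $(v_1,\dots,v_n)$ such that:

**(a)** Always $v_i(M)\le 7V$ for all $i$, and there are disjoint bundles $O_i$ with $v_i(O_i)\ge V/2$.

**(b)** For every fixed order, every menu mechanism has expected welfare $O(nV/k)$.

*Proof of Theorems 1 and 2.* Given $m$, take $k=\Theta((\log\log m)^{1/13})$ and pad with worthless items. Averaging (b) over coins and orders gives Theorem 1.

For Theorem 2, put $\delta=\sqrt{(s+1)/k}$. We may assume $\delta\le1/2$. Draw a profile, and take $n'=\lfloor\delta n/(s+1)\rfloor$ bidders, each with valuation $v_i$ for an independent uniform index $i$. Call a real bidder *fresh* if her index occurs in no sample and no earlier arrival. Each is fresh with probability at least $1-\delta$. By (a), the expected optimum is at least $n'V/4$, and non-fresh bidders contribute at most $7\delta n'V$ in expectation.

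Fix the coins and all indices, and order the population by first appearance, with undrawn indices last. The mechanism induces a menu mechanism on this population. Fresh bidders receive their actual menus, and everyone else is offered only the empty bundle. Non-fresh arrivals are simulated from valuations already seen, and their items are discarded. By (b), fresh bidders contribute $O(nV/k)=O(\delta n'V)$. Some profile therefore has ratio $\Omega(1/\delta)$. ∎

It remains to prove Proposition 3.

## 3. The construction

### Parameters

Set
$$G=k^3,\quad D=G^2,\quad b=k^2,\quad R=2k^2,\quad T=50k,\quad L=R+T+1,\quad J=Gn2^nT.$$
Items belong to *classes* $c\in[D]$. Class $c$ lies in *group* $g(c)=\lceil c/G\rceil$. Let $K\le2b^L$ be the number of nodes of the complete $b$-ary tree of depth $L$.

Write $x\lesssim y$, or $x=O^*(y)$, if $x\le 2^{2^{O(n)}}y$ with an absolute constant in the exponent. These hidden factors never depend on the next parameter, $B_0$. Choose $B_0=2^{2^{C_0n}}$, with the integer $C_0$ large enough that each of the finitely many hidden factors below is at most $\sqrt{B_0}$. Define
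$$\beta_c=B_c^{-K},\qquad B_{c+1}=\beta_c^{-7},\qquad \Gamma=\beta_D^{-20}.$$

Write $c'\prec c$ if $g(c')<g(c)$, or if $g(c')=g(c)$ and $c'>c$. If $c$ is the $i$-th class in the order $\prec$, it has $m_c=\Gamma^i$ items. Since $\log B_D=(7K)^D\log B_0$ and $D\log K=O(k^8\log k)$, there are $2^{2^{O(n)}}$ items in total.

### Values

Number the tree nodes by $\nu(\cdot)\in\{0,\dots,K-1\}$ in depth-first preorder, visiting children in increasing order. For a leaf $y\in[b]^L$ and a *rank* $\rho\in[L]$, put
$$a_{c,\rho}(y)=\kappa_cB_c^{\nu(y_1\dots y_\rho)},\qquad q_c(y)=a_{c,L}(y),$$
where $\kappa_c$ is chosen so that $\sum_y1/q_c(y)=m_c$. If $y_\rho<b$, let $y^{+\rho}$ be $y$ with digit $\rho$ increased by one. Then
$$a_{c,\rho}(y)\le a_{c,\rho+1}(y)/B_c,\qquad q_c(y)\le a_{c,\rho}(y^{+\rho})/B_c. \tag{1}$$
Any two values of class $c$ are within a factor $1/\beta_c$. The largest, $q_c^*$, therefore satisfies $q_c^*\le b^L/(\beta_cm_c)$.

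Call a probability *negligible* if it is $O^*(e^{-1/\beta_D})$. McDiarmid's inequality and the bound on $q_c^*$ give the following.

**Concentration.** Consider a function of at most $m_c$ independent variables, each of which can change it by at most $3q_c^*$. It is within $\beta_D^7$ of its mean except with probability $2\exp(-\beta_D^{17}m_c)$. This probability remains negligible after a union bound over $\exp(O^*(m_c/\Gamma))$ events.

### Item data

Each item of class $c$ independently draws the following *data*. The components are independent except where indicated.

- A **leaf** $y$, with probability $1/(m_cq_c(y))$.
- A **role**, uniform in $([n]\times[L])\cup\{\bot\}$. Each role has probability $\alpha=1/(nL+1)$. An item with role $(i,\rho)$ is *owned* by $i$ and is called her *probe* of rank $\rho$. Probes of rank $L$ are *top probes*.
- A number $u$, uniform in $[0,1]$.
- For each $\rho\in[R]$, a uniformly random polynomial $f_\rho$ of degree less than $\rho$ with $f_\rho(0)=y_\rho$. The field is a prime field of size in $(n,2n]$.
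- A **label** $x_\tau\sim\mathrm{Bernoulli}(\pi_\tau)$ for each *coordinate* $\tau$ of class $c$.

Each class has its own coordinates, of two kinds.

- Each bidder $i\in[n]$ is a coordinate, with $\pi_i=k^2/n$. Its only *participant* is $i$.
- A *token* is a tuple $\tau=(d,i,Q,\rho)$ with $d<c$, $g(d)=g(c)$, $i\in[n]$, $Q\subseteq[n]\setminus\{i\}$ and $R<\rho\le R+T$. Its *writer* is $i$, its participants are $Q\cup\{i\}$, and $\pi_\tau=1/(k^2J)$.

For an item, let $H$ be the set of bidders with label 1 and $X$ the set of tokens with label 1. A class has at most $J$ tokens. A union bound and Chebyshev's inequality give
$$\Pr[X\ne\emptyset]\le k^{-2},\qquad \Pr[|H|\ge R]\le k^{-2}. \tag{2}$$

Bidder $i$'s **share** for the item is $(f_1(i),\dots,f_R(i))$ if $i\in H$, and blank otherwise. Any $\ell$ non-blank shares determine the first $\min(\ell,R)$ digits of $y$. Their joint law does not depend on the remaining digits.

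The **content** of a token $\tau=(d,i,Q,\rho)$ for the item is $(y_1,\dots,y_\rho)$ if $\tau\in X$, and blank otherwise.

For an item $j$ write $q_j=q_c(y)$. For a probe of rank $\rho$ write $a_j=a_{c,\rho}(y)$.

### Ciphertexts, messages and tables

All objects below are encoded as bit strings of fixed lengths.

For each token $(d,i,Q,\rho)$ of class $c$, concatenate its contents over all items of class $c$. Give each member of $Q$ a fresh uniform string of that length, called one of her *$d$-pads*. The token's **ciphertext** is the XOR of the contents with these $|Q|$ pads.

Each coordinate has a **message**:

- The message of coordinate $i$ in class $d$ consists of all of $i$'s $d$-pads and her shares for all items in groups before $g(d)$.
- The message of a token $(d,i,Q,\rho)$ consists of the shares of all members of $Q$ for all items in groups before $g(d)$.

A message of class $c$ concerns only classes $c'\prec c$, so its length is $O^*(m_c/\Gamma)$.

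For each item $j$ and each coordinate $\tau$ of its class, a **table** $\Lambda_{j,\tau}$ assigns a bit to every string of the length of $\tau$'s message. The entry at the true message is the label $x_{j,\tau}$. All other entries are independent $\mathrm{Bernoulli}(\pi_\tau)$ bits.

Bidder $t$'s **view** consists of her shares, her pads, the ciphertexts of tokens she writes, and her probes with their ranks, leaves, numbers $u_j$ and tables. Her valuation will be a function of her view.

### Valuations

Bidder $t$ has two *readers* for each class $c$.

| Reader | Coordinates it may use | Probes it uses | Precision $\beta$ |
|---|---|---|---|
| Share reader | bidders other than $t$ | all her class-$c$ probes | $\beta_c$ |
| Token reader | tokens in which $t$ does not participate | her top class-$c$ probes | $\beta_0$ |

In both cases $q_j\le a_j/\beta$ on the probes used.

A *state* $\omega$ of a reader consists of a set $C$ of its coordinates, a *guess* $\mu_\tau$ for the message of each $\tau\in C$, and signs $\varepsilon_{y,\rho,I}\in\{\pm1\}$ for all $y,\rho$ and nonempty $I\subseteq C$. There are $\exp(O^*(m_c/\Gamma))$ states. For a probe $j$ used by the reader, with leaf $y$ and rank $\rho$, set
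$$z_j^\omega=\beta^4q_j\sum_{\emptyset\ne I\subseteq C}\varepsilon_{y,\rho,I}\prod_{\tau\in I}\big(\Lambda_{j,\tau}(\mu_\tau)-\pi_\tau\big).$$

A clause $\gamma$ specifies a state for each of the $2D$ readers. Its *penalty* $\mathrm{pen}(\gamma)$ is the sum of $\beta^5|C|$ over the readers. It gives each probe $j$ of $t$ the weight
$$w_j^\gamma=a_j(1+u_j)+\sum_{\text{readers using }j}z_j^\omega-\mathbf 1[j\text{ is top}]\,q_j\,\mathrm{pen}(\gamma).$$
By the choice of $B_0$, this weight always lies in $[a_j/2,3a_j]$.

The weights on all other items are called *bids*. To compute the bids in class $c$, treat all guesses as true and obtain prefixes of leaves in two ways.

1. Let $Q_c$ be the union of the sets $Q$ of all tokens selected by the token readers of groups after $g(c)$. The guesses supply the class-$c$ shares of $Q_c$. Add $t$'s own shares and interpolate.
2. For each $d<c$ in the same group, let $C_d$ be the set selected by the share reader of class $d$. The guesses supply the $d$-pads of $C_d$. Use them to decrypt the class-$c$ tokens $(d,t,C_d,\rho)$ for all $\rho$.

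If the longest prefix obtained for an item has length $\rho\ge1$, the bid is $12a_{c,\rho}$, evaluated at that prefix. Otherwise it is zero. If the guesses used are malformed or inconsistent, or the class-$c$ bids sum to more than the *cap* $24b^L/B_c$, set all class-$c$ bids to zero.

Define the XOS valuation $v_t(A)=\max_\gamma\sum_{j\in A}w_j^\gamma$.

The share reader of class $c$ affects bids only in classes greater than $c$. Since $1/B_{c+1}=\beta_c^7$ and $1/B_1=\beta_0^7$, the caps imply:
$$\text{changing one reader's state changes the total bid on any bundle by }O^*(\beta^7). \tag{3}$$

### Balanced instances

The *type* of an item is $\theta=(y,\text{role},H,X)$. The expected number of class-$c$ items of this type is
$$N_c(\theta)=\alpha\Pr[H]\Pr[X]/q_c(y)\gtrsim1/q_c^*.$$
Call the instance *balanced* if every type count is within a factor 2 of its expectation. By Chernoff bounds, this fails with negligible probability.

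Let $\mathrm{Top}_t(A)$ be the sum of $q_j$ over the top probes of $t$ in $A$, and put $V=\alpha Db^L$. In a balanced instance, $\sum_jq_j\le2b^L$ in every class, $\mathrm{Top}_t(M)\in[V/2,2V]$, and
$$\mathrm{Top}_t(A)\le v_t(A)\le3\,\mathrm{Top}_t(A)+V/k. \tag{4}$$
The lower bound uses the clause with all sets empty. The upper bound holds because the other probes and all bids contribute $O^*(1/B_1)$.

The distribution in Proposition 3 is this construction conditioned on balance. Part (a) follows from (4).

For (b), we analyze the unconditioned construction. We show that, except with negligible probability, the welfare is $O(nV/k)$. With (a), this suffices.

We take the order to be $1,\dots,n$. Other orders follow by relabeling, since the evaluation points of the polynomials need only be distinct and nonzero. When discussing bidder $t$, write $S=[t-1]$.

## 4. What earlier bidders know

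**Lemma 4.** Fix $U\subseteq[n]$ and $g_0\ge0$. Call a coordinate *hidden* if it lies in a group after $g_0$ and has a participant outside $U$. Call a $d$-pad hidden if $g(d)>g_0$ and its holder is outside $U$. Let $\mathcal P$ consist of all item data except hidden labels, all non-hidden pads, and all tables of non-hidden coordinates.

Conditional on $\mathcal P$, the entries of the tables of hidden coordinates are $\mathrm{Bernoulli}(\pi_\tau)$, the ciphertexts of hidden tokens written by $U$ are uniform, and all of these are mutually independent.

*Proof.* Non-hidden messages involve no hidden label or pad, so neither does $\mathcal P$. We delete the objects in the statement in batches. We check that each batch has the claimed law conditional on $\mathcal P$ and all remaining objects. Process the classes $d$ with $g(d)>g_0$ in decreasing $\prec$ order.

First delete the hidden tables of class $d$. Apart from these tables, hidden class-$d$ labels affect only two kinds of objects: hidden tables of later groups, and class-$d$ ciphertexts. The latter belong to tokens with first entry $d'\succ d$. Those among our objects have all been deleted already. Thus the planted entries are fresh Bernoulli bits, independent also of the class-$d$ messages. The tables have the claimed law wherever those entries are planted.

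Next delete the ciphertexts of hidden tokens with first entry $d$ and writer in $U$. Each uses a hidden $d$-pad. That pad occurs elsewhere only in the message of a hidden class-$d$ coordinate, whose tables were just deleted. Hence these ciphertexts are independent and uniform. ∎

Fix $t$ and $c$. Call a class-$c$ item *unseen* if no member of $S$ owns it. Its *trace* consists of the shares of $S$ and the contents of the tokens written by $S$.

Apply the definition of "hidden" with $U=S$ and $g_0=g(c)$. Let $\mathcal F_{t,c}$ consist of:

- the views of $S$;
- all data of items outside class $c$, except hidden labels;
- all data of class-$c$ items owned by $S$;
- the traces of the unseen items.

**Lemma 5.** Conditional on $\mathcal F_{t,c}$, the data of the unseen items are independent. Each has its prior law conditioned on being unseen and on its trace.

*Proof.* This is immediate if the views are omitted from $\mathcal F_{t,c}$. It therefore suffices to show that the law of the views, given all non-hidden item data, depends only on the other three parts of $\mathcal F_{t,c}$.

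Sample the non-hidden pads. The shares of $S$ are known, and so are the contents of non-hidden tokens written by $S$. This determines the ciphertexts of those tokens.

Every non-hidden message is also determined. In groups up to $g(c)$, messages contain no class-$c$ shares. In later groups, non-hidden messages contain only shares and pads of $S$. We can therefore sample the non-hidden tables of items owned by $S$. The remaining tables and ciphertexts in the views are independent noise by Lemma 4. ∎

The secret-sharing property gives the following.

**Trace rule.** Two unseen types $(y,\cdot,H,X)$ and $(y',\cdot,H',X')$ induce the same law of the trace if:

- $H\cap S=H'\cap S$;
- $X$ and $X'$ contain the same tokens written by $S$;
- $y$ and $y'$ agree on the first $\min(R,|H\cap S|)$ digits, and on the first $\rho$ digits for every such token of rank $\rho$.

## 5. What a utility-maximizing bidder does

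Let $(A_t,\xi_t)$ be the entry that bidder $t$ receives, and let $\gamma_t$ be a clause attaining $v_t(A_t)$. Call $t$ *active* if $\mathrm{Top}_t(A_t)\ge\sigma:=\alpha b^L/k$.

A guess for a coordinate $\tau$ is *honest* if all participants of $\tau$ lie in $S$ and the guess is the true message. A clause is honest if all its guesses are.

### The chosen clause is honest

**Lemma 6.** Except with negligible probability, $\gamma_t$ is honest for every active $t$.

*Proof.* Fix $t$ and one of her readers, with class $c$ and precision $\beta$. Apply Lemma 4 with $U=[t]$ and $g_0=0$. Condition on $\mathcal P$ and the views of $[t]$, except for two families of variables on this reader's probes: the numbers $u_j$, and the table entries corresponding to this reader's dishonest guesses.

These variables remain independent with their prior laws. For a coordinate with a participant after $t$, this is Lemma 4. For any other coordinate of the reader, a dishonest guess points to an unplanted entry. The conditioning fixes $t$'s menu and all leaves. We may assume $\sum_jq_j\le2b^L$ in class $c$, and that some menu entry has $\mathrm{Top}_t(A)\ge\sigma$.

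Fix a state $\omega$ containing a dishonest guess. Obtain $\omega^\circ$ by deleting its dishonest coordinates and the signs involving them. Put $\Delta_j=z_j^\omega-z_j^{\omega^\circ}$. Every term of $\Delta_j$ contains an independent mean-zero factor. Thus the $\Delta_j$ have mean zero, are independent of each other and of $u$, and satisfy $|\Delta_j|\le2^J\beta^4q_j$.

Let $\tilde w^\gamma$ be $w^\gamma$ with the terms $a_ju_j$ on this reader's probes removed. For a vector $\zeta$ supported on those probes, define
$$\Phi(\zeta)=\max\big\{\tilde w^\gamma(A)+\zeta(A)-\xi\big\}.$$
The maximum is over menu entries with $\mathrm{Top}_t(A)\ge\sigma$ and clauses in which this reader has state $\omega^\circ$. The function $\Phi$ is fixed by the conditioning. It is nondecreasing and 1-Lipschitz in each coordinate.

If $\phi$ is nondecreasing and 1-Lipschitz, then $F(z)=\mathbb E\,\phi(au+z)$ has derivative $(\phi(a+z)-\phi(z))/a$, which is $(1/a)$-Lipschitz. Hence $F(z)\le F(0)+F'(0)z+z^2/(2a)$. Write $au$ for the vector $(a_ju_j)_j$. Adding the $\Delta_j$ one at a time gives
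$$\mathbb E\,\Phi(au+\Delta)-\mathbb E\,\Phi(au)\le\sum_j\frac{\mathbb E\Delta_j^2}{2a_j}\lesssim\beta^7\sum_jq_j\lesssim\beta^7.$$
By concentration and a union bound, except with negligible probability,
$$\Phi(au+\Delta)\le\Phi(au)+O^*(\beta^7)$$
holds for all such $\omega$ simultaneously.

Suppose $t$ is active and $\gamma_t$ uses $\omega$. The penalty of $\omega$ exceeds that of $\omega^\circ$ by at least $\beta^5$. By (3), her utility is at most
$$\Phi(au+\Delta)-\beta^5\sigma+O^*(\beta^7)<\Phi(au).$$
But some menu entry gives her utility at least $\Phi(au)$, a contradiction. A union bound over bidders and readers finishes the proof. ∎

### The chosen clause detects every dependence

Define the *purchase frequency*
$$\varphi_{t,c}(\theta)=\frac{\#\{\text{class-}c\text{ items of type }\theta\text{ in }A_t\}}{N_c(\theta)}.$$
The bundles $A_t$ are disjoint, so in a balanced instance
$$\sum_t\varphi_{t,c}(\theta)\le2. \tag{5}$$

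In the following averages the run is fixed, $y$ is **uniform** on $[b]^L$, and $H',X'$ have their prior product laws. Call a token *past* if all its participants lie in $S$. Define
$$\begin{aligned}
p_{t,c,\rho}(H)&=\mathbb E\big[\varphi_{t,c}(y,(t,\rho),H',X')\mid H'\cap S=H\cap S\big],\\
o_{t,c}(X)&=\mathbb E\big[\varphi_{t,c}(y,(t,L),H',X')\mid X'\text{ agrees with }X\text{ on past tokens}\big],\\
\bar p_{t,c}&=\mathbb E\big[\varphi_{t,c}(y,(t,L),H',X')\big].
\end{aligned}$$

Let $C_{t,c}$ and $C'_{t,c}$ be the sets selected in $\gamma_t$ by the share reader and the token reader of class $c$. Let $Q_{t,c}$ be the set $Q_c$ of $\gamma_t$.

**Lemma 7.** Suppose the instance is balanced and $\gamma_t$ is honest. If $H_1,H_2$ agree on $C_{t,c}$, then $|p_{t,c,\rho}(H_1)-p_{t,c,\rho}(H_2)|\le k^{-2}$ for every $\rho$. If $X_1,X_2$ agree on $C'_{t,c}$, then $|o_{t,c}(X_1)-o_{t,c}(X_2)|\le k^{-2}$.

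*Proof.* Take either reader, with selected set $C$ and precision $\beta$. Let $C^+\supseteq C$ contain all its coordinates whose participants lie in $S$. Put $\psi_I(x)=\prod_{\tau\in I}(x_\tau-\pi_\tau)$.

For a leaf $y$ and a rank $\rho$ used by the reader, the sum of $q_j\psi_I(x_j)$ over the corresponding probes in $A_t$ equals $\alpha\hat\varphi(y,\rho,I)$, where
$$\hat\varphi(y,\rho,I)=\mathbb E_{H',X'}\big[\varphi_{t,c}(y,(t,\rho),H',X')\,\psi_I\big].$$
Extend the state to $C^+$ with the true messages. Keep the old signs and choose the new ones optimally for $A_t$. The $z$-terms on $A_t$ increase by
$$\alpha\beta^4\sum_{y,\rho}\ \sum_{I\subseteq C^+,\ I\not\subseteq C}|\hat\varphi(y,\rho,I)|.$$
The penalty and the bids lose $O^*(\beta^5)$. Since $\gamma_t$ is optimal for $A_t$, each displayed coefficient is $O^*(\beta)$.

The $\psi_I$ with $I\subseteq C^+$ form an orthogonal basis for functions of the labels in $C^+$. There are $O^*(1)$ of them, with $|\psi_I|\le1$ and $\mathbb E\psi_I^2\gtrsim1$. Hence the conditional mean of $\varphi_{t,c}(y,(t,\rho),\cdot,\cdot)$ given the labels in $C^+$ is uniformly within $O^*(\beta)$ of a function of the labels in $C$. Average over $y$. ∎

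### Higher weights are served almost as often

Under an honest clause in a balanced instance, each bid is at most $12q_j/B_c$, so the caps do not bind. The bid on an item then depends only on its type. Define the *nominal value* of a type to be this bid if its role is $\bot$, and $a_{c,\rho}(y)$ if its role is $(t,\rho)$.

**Lemma 8.** Except with negligible probability, the following holds for every active $t$ and every class $c$. Let $\theta'$ be a probe type of $t$, and let $\theta$ be a probe type of $t$ or a type with role $\bot$. Suppose they induce the same law of the trace, and the nominal value of $\theta$ is at least 12 times that of $\theta'$. Then
$$\varphi_{t,c}(\theta)\ge\varphi_{t,c}(\theta')/12-k^{-2}.$$

*Proof.* An honest clause is specified by its *shape*, meaning its sets and signs. There are $\exp(O^*(1))$ shapes. Fix $t$, $c$, distinct types $\theta,\theta'$ with the same trace law, and a shape. We take a union bound over these choices at the end.

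Let $\hat w$ be the weight vector of this shape with the true messages, with no caps, and with all bids in groups after $g(c)$ set to zero. Each $\hat w_j$ is a fixed function of item $j$'s own data. The menu is determined by $\mathcal F_{t,c}$. So are the weights of all items other than the unseen class-$c$ items, because probe weights use only labels whose participants lie in $S$. Put
$$\Psi(\hat w)=\max_{(A,\xi)\text{ in the menu}}\big(\hat w(A)-\xi\big).$$

Let $N=\min(N_c(\theta),N_c(\theta'))$. Independently mark each item of type $\theta$ with probability $N/N_c(\theta)$, and each item of type $\theta'$ with probability $N/N_c(\theta')$. Redraw the data of each marked item from the prior, conditioned on the other type and the same trace. Let $\hat w'$ be the resulting weights.

This operation exchanges equal probability masses between two types with the same trace law. It therefore preserves each unseen item's law given its trace. By Lemma 5, $\hat w$ and $\hat w'$ have the same law given $\mathcal F_{t,c}$. Concentration gives, except with negligible probability,
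$$\Psi(\hat w')\le\Psi(\hat w)+2\beta_D^7.$$

Now suppose the instance is balanced and $\gamma_t$ is honest with this shape. The omitted bids total $O^*(\beta_c^7)$, so
$$\Psi(\hat w)\le\hat w(A_t)-\xi_t+O^*(\beta_c^7).$$
Also $\Psi(\hat w')\ge\hat w'(A_t)-\xi_t$. Therefore $\hat w'(A_t)-\hat w(A_t)\lesssim\beta_c^7$.

Let $h\le q_c^*$ be the nominal value of $\theta$. Items of type $\theta$ have weight in $[h/2,3h]$, and items of type $\theta'$ have weight in $[0,h/4]$. Let $Y$ and $Y'$ count the marked items of original types $\theta$ and $\theta'$ in $A_t$. Then
$$\hat w'(A_t)-\hat w(A_t)\ge hY'/4-3hY.$$
Given the original instance, the marks are independent, with $\mathbb EY=N\varphi_{t,c}(\theta)$ and $\mathbb EY'=N\varphi_{t,c}(\theta')$. Concentration over the marks yields
$$hN\big(\varphi_{t,c}(\theta')/4-3\varphi_{t,c}(\theta)\big)\lesssim\beta_c^7.$$
Finally, $h\ge\beta_cq_c^*$ and $N\gtrsim1/q_c^*$, so $hN\gtrsim\beta_c$. The claim follows, using Lemma 6 and the union bound. ∎

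## 6. Bounding the welfare

Fix a balanced run in which the conclusions of Lemmas 6 and 8 hold. The rest of the argument is deterministic.

By the definition of $N_c$,
$$\mathrm{Top}_t(A_t)=\alpha b^L\sum_c\bar p_{t,c}.$$
By (4), it suffices to prove
$$\sum_{t,c}\bar p_{t,c}=O(nD/k). \tag{6}$$
Call a pair $(t,c)$ *open* if $\bar p_{t,c}\ge1/k$. In that case $t$ is active.

### Blocking bids reveals the shares used

**Lemma 9.** Let $(t,c)$ be open and $\rho\le R$. If $p_{t,c,L}(H)\ge1/k$ and $p_{t,c,\rho}(H)<1/(20k)$, then $|H\cap C_{t,c}|\ge\rho$.

*Proof.* Suppose $H_0=H\cap C_{t,c}$ has fewer than $\rho$ elements. For $H'\cap S=H_0$ and $y_\rho<b$, apply Lemma 8 to
$$\theta=(y^{+\rho},(t,\rho),H',\emptyset),\qquad\theta'=(y,(t,L),H',\emptyset).$$
Its hypotheses hold by the trace rule and (1).

Average over $y$ and $H'$. The map $y\mapsto y^{+\rho}$ is injective, frequencies lie in $[0,2]$, and the omitted cases $y_\rho=b$ or $X'\ne\emptyset$ have probability at most $2k^{-2}$. Hence
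$$p_{t,c,\rho}(H_0)\ge p_{t,c,L}(H_0)/12-O(k^{-2}).$$
By Lemma 7, the same inequality holds with $H$ in place of $H_0$. For large $k$ this contradicts the hypotheses. ∎

### Limited supply passes the shares on

**Lemma 10.** Let $d<e$ lie in the same group. Let $t_1<\dots<t_T$ be bidders with every $(t_\ell,e)$ open, and define the class-$e$ tokens
$$\tau_\ell=(d,t_\ell,C_{t_\ell,d},R+\ell).$$
Then $\tau_\ell\in C'_{t_{\ell'},e}$ for some $\ell<\ell'$.

*Proof.* Suppose not, and write $X_\ell=\{\tau_1,\dots,\tau_\ell\}$. Fix $\ell$ and put $t=t_\ell$. The tokens of $X_{\ell-1}$ are past for $t$, and none is in $C'_{t,e}$. By Lemma 7 and (2),
$$o_{t,e}(X_{\ell-1})\ge o_{t,e}(\emptyset)-k^{-2}\ge1/k-O(k^{-2}).$$
The tokens that are not past are all absent with probability at least $1-k^{-2}$. Thus
$$\mathbb E_{y,H}\,\varphi_{t,e}(y,(t,L),H,X_{\ell-1})\ge1/k-O(k^{-2}).$$

Put $\rho=R+\ell$. For $y_\rho<b$, compare
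$$\theta=(y^{+\rho},\bot,H,X_T),\qquad\theta'=(y,(t,L),H,X_{\ell-1}).$$
The tokens of $X_T$ written by $S$ are exactly $X_{\ell-1}$. Their ranks are less than $\rho$, as is $R$, so the trace rule applies. Bidder $t$ decrypts $\tau_\ell$, so her bid on $\theta$ is at least $12a_{e,\rho}(y^{+\rho})\ge12q_e(y)$. Lemma 8 and averaging give
$$\mathbb E_{y,H}\,\varphi_{t_\ell,e}(y,\bot,H,X_T)\ge1/(20k).$$
The sum over $\ell$ is at least $T/(20k)>2$, contradicting (5). ∎

### Counting

Draw a set $H$ from its prior, keeping the run fixed. Call $(t,c)$ *relevant* if it is open, $p_{t,c,L}(H)\ge1/k$, and $|H\cap[t-1]|<R$. Since $\bar p_{t,c}=\mathbb E_H\,p_{t,c,L}(H)$, (2) gives
$$\bar p_{t,c}\le1/k+2k^{-2}+2\Pr_H[(t,c)\text{ is relevant}]. \tag{7}$$

For a relevant pair, let $r_{t,c}$ be the largest $\rho\le R$ with $p_{t,c,\rho}(H)<1/(20k)$, or 0 if there is none. Lemma 9 gives
$$r_{t,c}\le|H\cap C_{t,c}|<R. \tag{8}$$
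Call a relevant pair *exposed* if $|H\cap Q_{t,c}|\ge r_{t,c}$. Relevance and exposure depend on $H$ only through $H\cap[t-1]$.

**Exposed pairs.** Suppose $(t,c)$ is exposed and $t\in H$, and write $r=r_{t,c}$. On any type $(y,\bot,H,X)$, bidder $t$ holds at least $r+1$ non-blank shares, counting her own. She therefore bids at least $12a_{c,r+1}(y)$.

Apply Lemma 8 to this type and $(y,(t,r+1),H',X)$, where $H'\cap S=H\cap S$. Averaging over $y$, $X$ and $H'$ gives
$$\mathbb E_{y,X}\,\varphi_{t,c}(y,\bot,H,X)\ge p_{t,c,r+1}(H)/12-k^{-2}\ge1/(300k).$$
By (5), for each $c$ and $H$ there are at most $600k$ such bidders $t$.

The event $t\in H$ has probability $k^2/n$ and is independent of whether $(t,c)$ is exposed. So the expected number of exposed pairs is at most $600nD/k$.

**Unexposed pairs.** Fix $H$ and $r\in\{0,\dots,R-1\}$. Let $Z$ be the set of relevant, unexposed pairs with $r_{t,c}=r$. For $d<e$ in the same group, put
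$$W_{d,e}=\{t:(t,d)\in Z\text{ and }(t,e)\in Z\}.$$
Call $t'\in W_{d,e}$ *informed* for $(d,e)$ if $C'_{t',e}$ contains a token $(d,t,C_{t,d},\rho)$ with $t\in W_{d,e}$. By Lemma 10, fewer than $T$ members of $W_{d,e}$ are uninformed. There are at most $G^3$ pairs $(d,e)$. Hence all but $TG^3$ bidders $t'$ are informed for every $(d,e)$ with $t'\in W_{d,e}$.

Take such a bidder $t'$. Suppose $Z$ contained $(t',c)$, $(t',d)$ and $(t',e)$ with $d<e$ and $g(c)<g(d)=g(e)$. Since $t'$ is informed, $Q_{t',c}\supseteq C_{t,d}$ for some $t$ with $(t,d)\in Z$. By (8),
$$|H\cap Q_{t',c}|\ge|H\cap C_{t,d}|\ge r.$$
So $(t',c)$ would be exposed, a contradiction.

Therefore, after the first group in which $t'$ has a pair in $Z$, she has at most one pair per group. She has at most $2G$ pairs in total, and so $|Z|\le2Gn+TG^3D$. Summing over $r$, the number of relevant unexposed pairs is at most
$$R\left(\frac2G+\frac{TG^3}{n}\right)nD=\frac{104\,nD}{k}.$$

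Substituting both counts into (7) proves (6). This proves Proposition 3, and with it Theorems 1 and 2. ∎
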